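\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
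\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Contracting endomorphisms of klt singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,x)$ be a complex singularity of klt type, not assumed to be isolated or quasi-homogeneous. We prove that it has a contracting finite endomorphism exactly when it is a finite quotient of a toric singularity. Applied to Cox rings, this shows that a rationally connected projective manifold with an int-amplified endomorphism is toric.
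\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\C$, except when we reduce modulo a prime.

Toric varieties have many endomorphisms, and they are expected to be the only rationally connected manifolds that do. An endomorphism $f$ of a projective variety is \emph{int-amplified} if $f^*H-H$ is ample for some ample $H$. The question below is due to Fakhruddin \cite{Fak03} in the polarized case and to Meng and Zhong \cite{MZg23} in general. It contains the older conjecture that follows it.

\begin{question}\label{q-toric}
Is a rationally connected projective manifold with an int-amplified endomorphism toric?
\end{question}

\begin{conjecture}\label{c-pn}
Projective spaces are the only Fano manifolds of Picard number one with an endomorphism of degree greater than one.
\end{conjecture}

Question \ref{q-toric} was answered for surfaces by Nakayama \cite{Nak02}, for Fano threefolds by Meng, Zhang and Zhong \cite{MZZ22}, and for Galois endomorphisms by Jiang and Luo \cite{JL26}. For cases of Conjecture \ref{c-pn}, see \cite{ARV99}, \cite{HM03}, \cite{HN11} and \cite{KT25}.

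Both problems are special cases of a local one. A finite endomorphism $f$ of a normal germ $(X,x)$ is \emph{contracting} if $(f^e)^*\fm_x\subseteq\fm_x^2$ for some $e$. An int-amplified endomorphism of a variety of Fano type induces such a map at the vertex of its Cox ring. So we ask which singularities have contracting endomorphisms. For surfaces the answer is due to Wahl \cite{Wah90} and Favre \cite{Fav10}. In higher dimension, Boucksom, de Fernex and Favre \cite{BdFF12} and Broustet and H\"oring \cite{BH14} showed that endomorphisms force $\Q$-Gorenstein singularities to be log canonical, and klt in the presence of ramification. We classify the klt ones. The endomorphism may be algebraic, analytic or formal.

\begin{mainthm}
Let $x$ be a closed point of a variety $X$ of klt type. The following are equivalent.
\begin{enumerate}
\item The germ $(X,x)$ has a contracting finite endomorphism.
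\item It is the quotient of a toric germ by a finite group.
\item It is the image of a toric germ under a finite morphism.
\end{enumerate}
\end{mainthm}

We deduce the Main Theorem from the next two theorems. We call a germ \emph{liftable} if its Cartier operator splits modulo a dense set of primes, and \emph{admissible} if it is klt and factorial with simply connected smooth locus (cf.~Notation \ref{notation}).

\begin{theorem}\label{t-lift}
Let $f$ be a finite endomorphism of a Gorenstein klt germ $X$. Suppose that $f$ is contracting, or that the singularity is isolated and $\deg f>1$. Then $X$ is liftable.
\end{theorem}

\begin{theorem}\label{t-smooth}
An admissible liftable germ is smooth.
\end{theorem}

For isolated singularities the hypotheses become topological.

\begin{corollary}\label{c-isolated}
Let $X$ be a normal $\Q$-Gorenstein isolated singularity whose link has finite fundamental group. If $X$ has a non-invertible finite endomorphism, then it is a finite quotient of a toric germ. If moreover $X$ is analytically $\Q$-factorial with simply connected link, then it is smooth.
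\end{corollary}

The graded case gives the global statements.

\begin{corollary}\label{c-global}
A projective variety of Fano type with an int-amplified endomorphism is a quasi-\'etale quotient of a toric variety. Question \ref{q-toric} has a positive answer, and Conjecture \ref{c-pn} holds.
\end{corollary}

\begin{remark}[\textbf{Scope and related work}]
Cusps and cones over abelian varieties show that the klt hypothesis cannot be dropped, and we do not classify the non-klt germs. The implication (3) $\Rightarrow$ (2) is the toric version of Gurjar's conjecture on finite images of smooth germs. That conjecture was recently proved in \cite{Q26a} and \cite{Q26b}, which we do not use. Frobenius liftable isolated complete intersections are studied in \cite{KW24} and \cite{KTa26}.
\end{remark}

We prove Theorem \ref{t-smooth} by splitting off one smooth factor at a time. Suppose that $X$ has no such factor.

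\begin{itemize}
\item[(\textbf{Step A})] A divisorial valuation preserved by the splittings is centred at $x$, and $X$ is isomorphic to its associated graded cone (Proposition \ref{p-val}).
\item[(\textbf{Step B})] Such a valuation exists, so $X$ is a cone (Proposition \ref{p-cone}).
\item[(\textbf{Step C})] We degenerate polynomial curves in $X_\reg$ until they pass through the vertex. Either the tangent sheaf becomes free on a finite cover, or we obtain a web on $X$. The web turns out to be a foliation, which contradicts factoriality (Proposition \ref{p-curves}).
\end{itemize}

Several ideas come from earlier work. Kawakami and Totaro \cite{KT25} used the trace of an endomorphism to imitate a lifting of Frobenius. Fixed forms, and their use along rational curves, are due to Achinger, Witaszek and Zdanowicz \cite{AWZ21}. Webs enter this subject in \cite{HM03} and \cite{HN11}, and Step C is a local form of Mori's bend and break. The only recent preprint on which the proof depends is \cite{Xu26}; see Theorem \ref{t-xu}.

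\section{Preliminaries}

\begin{notation}\label{notation}
We keep the following conventions throughout.
\begin{itemize}
\item A \emph{germ} $(X,x)=\Spec(R,\fm)$ is the henselization of a normal variety at a closed point. By Artin approximation, formally isomorphic germs are isomorphic. Also, a formal endomorphism can be replaced by an endomorphism of $R$ with the same jet of any given order. This preserves the hypotheses of our theorems.

\item A germ is a \emph{cylinder} if it is a product $X_1\times(\A^1,0)$. By Zariski's lemma, this holds if and only if some vector field $\theta\in\Der(R)$ does not vanish at $x$.

\item For a germ of klt type, $\pi_1(X_\reg)$ is finite \cite{Bra21}. The germ is \emph{admissible} if it is klt and $\widehat R$ is factorial with no non-trivial quasi-\'etale cover. It is then Gorenstein, and $\vol$ denotes a generator of $\omega_X$. We write $\Omega^{[i]}$ for reflexive forms.

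\item For a divisorial valuation $v$ of a field $K$, let $A(v)$ be its log discrepancy. Let $\Omega_v\subseteq\Omega_K$ be the $\OO_v$-lattice spanned by $\dlog K^*$.

\item A finite amount of data is defined over a finitely generated ring smooth over $\Z$. We reduce it at geometric closed points $s$, of characteristic $p$, and keep the same names. For general $s$, klt germs become strongly $F$-regular \cite{Tak04}, and the given coherent sheaves, discrepancies and ramification indices are preserved. The given extensions of valuations become tame, with separable residue extensions. We write $\Fr$ for Frobenius, $C$ for the Cartier operator, and $q=p^e$.

\item In characteristic $p$, a \emph{splitting} is an additive map $\xi:\Omega_K\to\Omega_K$ with
\[
\xi(a\alpha)=a^p\xi(\alpha),\qquad \xi(da)\in a^{p-1}da+dK .
\]
It extends to separable algebraic extensions and to all $\Omega_K^i$, and $C\circ\xi=\mathrm{id}$. It is \emph{regular} if it preserves $\Omega_R^{[1]}$. A divisorial valuation $v$, or the corresponding divisor, is \emph{invariant} if $\xi(\Omega_v)\subseteq\Omega_v$.

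\item A complex germ is \emph{liftable} if it has a regular splitting for a Zariski dense set of $s$. A pair $(X,D)$ with $D$ reduced, or a valuation $w$ over $X$, is \emph{liftable} if these splittings can be chosen to make the components of $D$, or $w$, invariant. For liftable objects, ``modulo $p$'' refers to a general $s$ in this dense set.
\end{itemize}
\end{notation}

The determinant of a splitting is non-zero, because $C\circ\xi=\mathrm{id}$. So over a separably closed field, every $\xi$-stable space of forms is spanned by \emph{fixed forms}, that is, forms with $\xi\omega=\omega$. A fixed form satisfies $C\omega=\omega$, hence is of the form $\dlog h$.

\begin{lemma}\label{l-basic}
Let $\xi$ be a regular splitting on $R$, in dimension $m$.
\begin{enumerate}
\item For a top form $\eta\ne0$, the map $\sigma(a)=C(a\,\xi\eta)/\eta$ is a Frobenius splitting of $R$, independent of $\eta$. Moreover $\xi(da)\in a^{p-1}da+dR$ for $a\in R$.
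\item If $\alpha\notin\fm_v\bigwedge^i\Omega_v$, then $\xi^e\alpha\notin\fm_v\bigwedge^i\Omega_v$. If $\xi(\vol)=h\cdot\vol$, then $v(h)\le(p-1)A(v)$, with equality for invariant $v$. In particular, a liftable pair with $K_X$ and $D$ Cartier is lc.
\item For $\theta\in\Der(R)$ and $\varphi\in\Hom(\Fr^e_*R,R)$, the formula $\alpha(\theta_\varphi)=\varphi\big((\xi^e\alpha)(\theta)\big)$ defines a vector field $\theta_\varphi$.
\item Let $\cW$ be a finite module with a $p$-linear map $\xi$ over a strictly henselian noetherian local ring with residue field $\kappa$. Then $\Fix(\cW)\otimes_{\F_p}\kappa\to\cW\otimes\kappa$ is injective, and $\xi$ is nilpotent on its cokernel.
\item Over the strict henselization of $R$ at a prime divisor $\{t=0\}$, there are fixed forms $\omega_1,\dots,\omega_{m-1}$ which together with $dt$ are a basis of the regular forms. If $\xi(dt)=a\,dt+\sum b_i\omega_i$, then $\ord a\le p-1$.
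\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first statement is checked in codimension one. If $db$ is regular, then so is $b-\sigma(b)^p$, which gives the second.

(2) In logarithmic coordinates one sees that $C$ maps the closed forms in $\fm_v\bigwedge^i\Omega_v$ into $\fm_v\bigwedge^i\Omega_v$. This gives the first statement. For the second, write $\vol=g\eta$, where $\eta$ generates $\bigwedge^m\Omega_v$ and $v(g)=A(v)$. Then $h=g^{p-1}\xi\eta/\eta$. For a liftable pair, $h$ vanishes on $(p-1)D$, so $v(D)\le A(v)$.

(3) The right side is $R$-linear in $\alpha$.

(4) This is standard for $\cW\otimes\kappa$. The map $1-\xi$ is injective on $\fm\cW$ by Krull's theorem. It is surjective there by Hensel's lemma, applied on a free cover. So fixed vectors lift uniquely.

(5) Let $z_1,\dots,z_{m-1}$ restrict to coordinates on the divisor. Since $C$ commutes with restriction, the forms $\xi^e(dz_i)$ restrict to independent forms for every $e$. By (4), the fixed forms span the cotangent space of the divisor. The bound on $a$ follows from (2).
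\end{proof}

\begin{lemma}\label{l-perm}
Let $X$ be a liftable germ.
\begin{enumerate}
\item Quasi-\'etale covers and normal finite images of $X$ are liftable. If $X=X_1\times\A^1$, then $X_1$ is liftable.
\item Suppose that $x$ is a fixed point of an affine variety with a torus action, and that $(X,D)$ is liftable with $D$ homogeneous. Then the splittings can be chosen \emph{homogeneous}, that is, multiplying weights by $p$.
\item If $X$ is of klt type, then the given splittings extend to homogeneous regular splittings on the multi-section ring of finitely many given Weil divisors.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a cover, pull back $\xi$. For a finite map $\pi$, use $(\deg\pi)^{-1}\Tr\circ\,\xi\circ\pi^*$. For $X_1$, pull back to $X$, apply $\xi$ and restrict to $X_1\times\{0\}$.

(2) We are asking for a section of the map of finite graded modules given by $C$ on closed logarithmic forms. A section over the henselization at the fixed point gives one near that point. Take its homogeneous part.

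(3) Let $D$ be one of the divisors. A multiple $lD$ is Cartier on an open set $U$ whose complement has codimension at least three. As $X$ is Cohen--Macaulay, $H^1(U,\OO)=0$. Let $s_i$ be local generators of $\OO(lD)$ and put $g_{ij}=s_i/s_j$. Write $\xi(\dlog g_{ij})=\dlog g_{ij}+dh_{ij}$ with $\sigma(h_{ij})=0$. The $h_{ij}$ form a cocycle of regular functions, so $h_{ij}=h_i-h_j$. Define $\xi(\dlog s_i)=\dlog s_i+dh_i$. This is regular over $X_\reg$, hence in codimension one.
\end{proof}

The next lemma is our source of invariant valuations.

\begin{lemma}\label{l-rees}
Let $\fa=(f_0,\dots,f_l)$ be an ideal of a complex affine domain or germ $B$, and let $v$ be a Rees valuation of $\fa$. Suppose that modulo $p$ we have $\xi(db)\in b^{p-1}db+dB$ for all $b\in B$, and $\xi(df_i)\in f_i^{p-1}df_i+d(\fa^p)$. Then $v$ is invariant.
\end{lemma}

\begin{proof}
Say $v(f_0)=v(\fa)$, and put $B'=B[\fa/f_0]$. The hypothesis gives $\xi(\dlog f_0)\in\dlog f_0+dB'$ and $\xi(db)\in b^{p-1}db+dB'$ for $b\in B'$. The residue field of $v$ is algebraic over the image of $B'$. So $\dlog f_0$ and $dB'$ span $\Omega_v$.
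\end{proof}

\begin{lemma}\label{l-graded}
Let $B$ be a $\Z^r$-graded klt domain, finitely generated over the ring $B_0=R$ of a germ, such that $\fn=\fm+\sum_{\chi\ne0}B_\chi$ is an ideal. If $B\otimes_R\widehat R$ is factorial with no non-trivial quasi-\'etale cover, then the germ at $\fn$ is admissible.
\end{lemma}

\begin{proof}
Let $\theta$ be a very general vector field of the torus. The $\theta$-stable ideals of $\widehat B_\fn$ are generated by homogeneous elements of $B\otimes\widehat R$. On an equivariant resolution we have $H^1(\OO)=0$, so $\theta$ lifts to an operator on each line bundle. The semisimple part of this operator has an eigensection, whose divisor is $\theta$-stable. Hence $\Cl(\widehat B_\fn)$ is generated by homogeneous primes, and is trivial.

Similarly, $\theta$ lifts uniquely to a quasi-\'etale cover of $\widehat B_\fn$, and the lift is semisimple. Its eigenvectors generate a quasi-\'etale cover of $B\otimes\widehat R$ of the same degree. So the degree is one.
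\end{proof}

Let $X$ be a germ of klt type and $X_1$ its universal quasi-\'etale cover. Then $\Cl(X_1)$ is free of finite rank, and the Cox ring of $X_1$ is finitely generated, factorial and klt \cite{BM24}. Over $X_{1,\reg}$ it defines a torus bundle. So its quasi-\'etale covers are abelian, hence trivial by factoriality. By Lemma \ref{l-graded}, its germ at $\fn$ is admissible. We call this germ the \emph{Cox cover} of $X$.

\begin{theorem}[{\cite[Theorem 1.1]{Xu26}; see also \cite[Corollary 6.2]{CT26}}]\label{t-xu}
The smooth locus of a klt Fano variety contains a free rational curve.
\end{theorem}

\section{From endomorphisms to liftings of Frobenius}

\begin{proof}[Proof of Theorem \ref{t-lift}]
Reduce at a general $s$, so that $p\nmid\deg f$. Both $X$ and $f$ lift to the Witt vectors of length two. Let $U=X_\reg$, and let
\[
o\in H^1(U,\Fr^*T_U)
\]
be the obstruction to lifting Frobenius to the lift of $U$. If $o=0$, the differential of a lifting, divided by $p$, is a regular splitting. So we must show that the annihilator $I\subseteq R$ of $o$ is the unit ideal. Note that $V(I)\subseteq\Sing X$.

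We claim that
\begin{equation}\label{e-compat}
\varphi(f^e_*I)\subseteq I\qquad\text{for all }\varphi\in\Hom_R(f^e_*R,R).
\end{equation}
Removing a subset of codimension two from $U$ is injective on $H^1$. So we may compute where $f^e$ is a finite flat map between regular schemes. There $(f^e)^*o=df^e(o)$, by functoriality of the obstruction. If $ao=0$, then $a\cdot(f^e)^*o=0$, and the projection formula gives $\varphi(a)o=0$. This proves \eqref{e-compat}.

Suppose $I\ne R$. For every point $y$, the map $\widehat\OO_{f(y)}\to\widehat\OO_y$ splits, by strong $F$-regularity. So \eqref{e-compat} gives $f^{-1}V(I)\subseteq V(I)$. Then $f$ permutes the generic points of the components of maximal dimension. After iteration, $f^{-1}(\fp)=\{\fp\}$ for a minimal prime $\fp$ of $I$.

Write $(f^e)^*\vol=J_e\vol$. If $J_1\in\fp$, then $J_e\in\fp^eR_\fp\subseteq IR_\fp$ for large $e$. The map $\Tr(\,\cdot\,/J_e)$ sends $J_e$ to the unit $\deg f^e$, which contradicts \eqref{e-compat}. Hence $f$ is quasi-\'etale at $\fp$. The $F$-signature of $R_\fp$ is positive, so its transformation rule \cite[Theorem B]{CST18} shows that $\deg f$ equals the residue degree at $\fp$. As $p\nmid\deg f$, the map $f$ is \'etale at $\fp$. In the isolated case $\fp=\fm$, so $\deg f=1$, a contradiction.

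Suppose that $f$ is contracting, and take $0\ne a\in\fp$. Since $f^e$ is \'etale at $\fp$, the $j$-th coefficient $b_j$ of the characteristic polynomial of $a$ with respect to $f^e$ lies in the symbolic power $\fp^{(j)}$. There is $c>0$ with $\fp^{(j)}\subseteq\fm^{\lceil cj\rceil}$ for all $j$ \cite{Swa00}. Let $v$ be a divisorial valuation centred at $\fm$. If $(f^e)^*\fm\subseteq\fm^N$, then $v((f^e)^*b_j)\ge cjN$ for all $j$, so $v(a)\ge cN$. This is impossible for large $N$.
\end{proof}

\section{Invariant divisors and valuations}

In Sections 4--6 we fix $n\ge2$ and assume Theorem \ref{t-smooth} in dimensions less than $n$. This section proves the following.

\begin{proposition}\label{p-val}
Let $X$ be an admissible germ of dimension $n$ which is not a cylinder. Let $w$ be a liftable divisorial valuation over $X$. Then $w$ is centred at $x$, and $X$ is the germ of a positively graded ring at its vertex.
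\end{proposition}

\begin{lemma}\label{l-plt}
Let $(Z,D)$ be liftable, where $Z$ is admissible and $D=\{u=0\}$ is a klt prime divisor. Then $\theta(u)=1$ for some vector field $\theta$.
\end{lemma}

\begin{proof}
The elements $\theta(u)$ form a non-zero ideal of $\OO_D$. Modulo $p$ we have $\xi(du)=u^{p-1}du+u^pdb$ with $b$ regular, so $\theta_\varphi(u)\equiv\varphi(u^{p-1}\theta(u))$ modulo $u$. As $Z$ is Gorenstein, the maps $\varphi(u^{p-1}\,\cdot\,)$ induce all of $\Hom(\Fr_*\OO_D,\OO_D)$. As $D$ is strongly $F$-regular, our ideal is the unit ideal.
\end{proof}

Let $w$ be an exceptional divisorial valuation over an admissible germ $Z=\Spec R$. Put $\fa_k=\{a\in R\mid w(a)\ge k\}$ and
\[
\cZ=\Spec\bigoplus_{k\in\Z}\fa_ku^{-k},\qquad Z_0=\{u=0\}=\Spec\bigoplus_{k\ge0}\fa_k/\fa_{k+1}.
\]
When these rings are finitely generated, we view $\cZ$ and $Z_0$ as germs at $\fn$.

\begin{lemma}\label{l-family}
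Suppose that $w$ is liftable and that its rings are finitely generated.
\begin{enumerate}
\item $\cZ$ is admissible and $(\cZ,Z_0)$ is liftable.
\item If $\theta(u)$ is a unit for some vector field $\theta$ on $\cZ$, then $Z\cong Z_0$.
\item If $\cZ$ is a cylinder, then $Z\cong Z_0$ or $Z$ is a cylinder.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\xi(\dlog u)=\dlog u$. The lattice of $\ord_u$ is spanned by $\Omega_w$ and $\dlog u$, so $Z_0$ is invariant. An exact form with a logarithmic pole along a divisor is regular there, so $\xi$ is regular. The element $u$ is prime, and $\{u\ne0\}=Z\times\Gm$. So the ring is factorial and has no quasi-\'etale cover, also after completing $R$. The pair is lc by Lemma \ref{l-basic}(2), so $\cZ$ is klt. Now apply Lemma \ref{l-graded}.

(2) We may take $\theta$ homogeneous with $\theta(u)=1$. Then $u\theta$ is a derivation of $R$ which acts as $k$ on $\fa_k/\fa_{k+1}$. Its eigenspaces identify the completions of $Z$ and $Z_0$.

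(3) We may assume $\theta(z)=1$, with $\theta$ homogeneous and $z=au^{-k}\in\fn$. If $a$ is a unit, then $k=-1$ and (2) applies. Otherwise $a\in\fm$. Evaluating at $(x,1)\in Z\times\Gm$, we find that the $Z$-component of $\theta$ does not vanish at $x$.
\end{proof}

\begin{lemma}\label{l-sink}
Let $Z=\Spec\bigoplus_{k\ge0}R_k$ be admissible at a point of $W=\Spec R_0$, and liftable with homogeneous splittings. Suppose $0<\dim W<n$. Then $Z$ is a cylinder, or some prime $t\in R_0$ defines an invariant divisor.
\end{lemma}

\begin{proof}
Factors of elements of degree zero have degree zero. So $W$ is factorial, and $Z\to W$ contracts no divisor and is smooth in codimension one. A connected quasi-\'etale cover of $W$ therefore pulls back to one of $Z$. Being a direct summand, $R_0$ has rational singularities, and $\xi$ restricts to it. Thus $W$ is admissible and liftable, hence smooth.

Let $\fg\subseteq T_W$ consist of the vector fields that lift to $Z$. If $\fg=T_W$, then $Z$ is a cylinder. Otherwise let $\fp$ be a minimal prime of the support of $T_W/\fg$, and work modulo $p$.

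First, $\fp\ne0$. Indeed, there is a homogeneous $c\ne0$ such that $c\theta$ extends to a derivation $\widetilde\theta$ on $Z$ for every $\theta\in T_W$. Choose a homogeneous $\varphi$ on $Z$ with $\varphi(c)=1$. If a form $\alpha$ on $W$ annihilates $\fg$, then testing it on $(b\widetilde\theta)_\varphi$ gives $\varphi(cb\cdot(\xi^e\alpha)(\theta))=0$ for all $b\in R_0$ and all $\theta$. So $\xi^e\alpha=0$ and $\alpha=0$.

The determinant of $\xi$ on $\Omega_{Z/W}$ is a regular section of $\omega_{Z/W}^{1-p}$. Multiplying by it extends every $\varphi\in\Hom(\Fr_*R_0,R_0)=\omega_W^{1-p}$ to $Z$, because the map $\sigma$ of $Z$ restricts to that of $W$. Hence $\fg$ is stable under all the operators $\theta\mapsto\theta_\varphi$ on $W$.

Localize at $\fp$, of height $h\ge1$. Choose $L$ with $\fp^LT_W\subseteq\fg$, and choose $\alpha\notin\fp\Omega_W$ with $\alpha(\fg)\subseteq\fp$. By stability, $(\xi^e\alpha)(\fg)\subseteq\fp^{[q]}$. So
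\[
\xi^e\alpha\in(\fp^{[q]}:\fp^L)\,\Omega_W=\big(\fp^{[q]}+\fp^{h(q-1)-L+1}\big)\Omega_W .
\]
If $h\ge2$, then $\xi^e\alpha\in\fp^q\Omega_W$ for large $e$. Restrict to a smooth curve through a general point of $V(\fp)$, along which $\alpha$ does not vanish at that point. There $\xi^e\alpha$ vanishes to order at least $q$, so $\alpha=C^e\xi^e\alpha$ vanishes, a contradiction.

Thus $\fp=(t)$. Applying $C^e$ on the divisor shows that $\alpha$ restricts to zero on it. Hence $\xi^e(dt)\in t^{q-L}\Omega_W$ for large $e$. Write $\xi(dt)=a\,dt+\sum b_i\omega_i$ as in Lemma \ref{l-basic}(5). The coefficient of $dt$ in $\xi^e(dt)$ is $a^{(q-1)/(p-1)}$, so $\ord a=p-1$. Then
\[
\sum b_i^q\omega_i=\xi^{e+1}(dt)-a^q\xi^e(dt)
\]
has order at least $pq-L$, so $\ord b_i\ge p$. This says that $\{t=0\}$ is invariant.
\end{proof}

\begin{lemma}\label{l-full}
Let $Z$ be positively graded and admissible, and let $(Z,D)$ be liftable with $D=\{t_1\cdots t_k=0\}$ for homogeneous primes $t_i$. If $\vol/(t_1\cdots t_k)$ has weight zero, then $Z$ is a cylinder.
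\end{lemma}

\begin{proof}
Put $\cE=\Omega_Z^{[1]}(\log D)$. The determinant of a homogeneous splitting on $\cE$ has weight zero, so it is a unit. Thus $\cE\cong\Fr^*\cE$ in codimension one, and $\cE$ has a homogeneous flat connection there modulo $p$. Homogeneous flat connections are parametrized by a scheme of finite type, so one exists over $\C$. Since $Z_\reg$ is simply connected, $\cE$ is free.

The weights of a basis of $\cE$ are permuted by multiplication by $p$, so they are zero. Modulo $p$, the part $\cE_0$ of weight zero is spanned by fixed forms $\dlog h$. By factoriality it is spanned by the $\dlog t_i$. So these are a basis of $\cE$. Let $\theta_i$ be the dual basis. At the generic point of $\{t_1=0\}$, the forms $dt_1,\dlog t_2,\dots,\dlog t_k$ are a basis of $\Omega_Z$. Hence $\theta_1/t_1$ is regular, and it sends $t_1$ to $1$.
\end{proof}

\begin{proposition}\label{p-div}
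Let $Z$ be admissible of dimension at most $n+1$. If $(Z,D)$ is liftable for some $D\ne0$, then $Z$ is a cylinder.
\end{proposition}

\begin{proof}
Liftable pairs on $Z$ are lc, so they have at most $\dim Z$ components \cite[Theorem 18.22]{K92}. Choose $D=\{t=0\}$ with the largest number of components. Let $W$ be the minimal lc centre of $(Z,D)$. If $W$ is a divisor, then $D=W$ is klt and Lemma \ref{l-plt} applies. Otherwise $\dim W<n$. By tie-breaking \cite[Proposition 8.7.1]{Kol07} and \cite[Corollary 1.4.3]{BCHM10}, there is a plt blowup of $Z$ extracting an lc place $w$ with centre $W$.

We show that $w$ is invariant. Since $A(w)=w(t)$, Lemma \ref{l-basic}(2) shows that $h/t^{p-1}$ is a unit at the generic point of $W$. So over the strict henselization at that point, $\xi$ identifies $\Fr^*\Omega(\log D)$ with $\Omega(\log D)$ in codimension one. The fixed forms are then defined on a quasi-\'etale Galois cover, whose degree is prime to $p$ \cite[Theorem A]{CST18}. They have the form $\dlog g$, so they lie in the extension of $\Omega_w$. The wedge product of a basis of them is a unit times $\vol/t$, which generates $\det\Omega_w$. So they span the extension of $\Omega_w$, and $w$ is invariant.

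The cone $Z_0$ of a plt blowup is klt. By Lemmas \ref{l-plt} and \ref{l-family}, $Z\cong Z_0$. Let $\mathcal D=\{tu^{-w(t)}=0\}$ and $D_0=\mathcal D|_{Z_0}$. The pair $(\cZ,Z_0+\mathcal D)$ is liftable, hence lc. So $D_0$ is reduced, and $(Z_0,D_0)$ is liftable by restriction. By maximality, the components of $D_0$ are defined by the initial forms of the prime factors of $t$. These have positive weight.

If $W$ is a point, then Lemma \ref{l-full} applies to $(Z_0,D_0)$, as $\vol$ has weight $A(w)=w(t)$. If not, we apply Lemma \ref{l-sink}. Its second alternative would add a component to $D_0$, against maximality.
\end{proof}

The following argument adapts the approximation theorem of \cite{ELS03}.

\begin{lemma}\label{l-fg}
The rings of a liftable exceptional divisorial valuation $w$ over an admissible germ $X$ are finitely generated.
\end{lemma}

\begin{proof}
Let $J$ be the Jacobian ideal of $X$. Fix $k>A(w)$ and a divisorial valuation $v$, and reduce modulo $p$. With $h$ as in Lemma \ref{l-basic}(2), put $N=w(h)=(p-1)A(w)$. Test ideals are subadditive up to $J$ \cite{Tak06} and are contained in multiplier ideals \cite{Tak04}. Hence
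\[
J^Nh^k\subseteq\tau(h^{k/N})^N\subseteq\fa_{k-A(w)}^N .
\]
As $v(h)\le(p-1)A(v)$, we get $v(\fa_{k-A(w)})\le v(J)+kA(v)/A(w)$. This inequality holds over $\C$ for every $v$. So
\[
\lct(\fa_{k-A(w)})^{-1}\le\lct(J)^{-1}+k/A(w),
\]
and $k\lct(\fa_k)$ tends to $A(w)$. Thus $w$ has log discrepancy less than one for some klt pair $(X,\fa_k^c)$. By \cite[Corollary 1.4.3]{BCHM10}, some $\Q$-factorial model has $w$ as its only exceptional divisor. This divisor is anti-ample, since $X$ is factorial.
\end{proof}

\begin{proof}[\textbf{End of Proof of Proposition \ref{p-val}}]
By Proposition \ref{p-div}, $w$ is exceptional. By Lemmas \ref{l-fg} and \ref{l-family}(1), Proposition \ref{p-div} applies to the total space $\cZ$. So $X$ is isomorphic to the germ of its associated graded ring, by Lemma \ref{l-family}(3). If the centre of $w$ had positive dimension, then $X$ would be a cylinder by Lemma \ref{l-sink} and Proposition \ref{p-div}.
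\end{proof}

\section{Reduction to cones}

Throughout this section, $X$ is an admissible liftable germ of dimension $n$ which is not a cylinder.

\begin{proposition}\label{p-cone}
$X$ is the germ of a positively graded ring at its vertex.
\end{proposition}

We need two lemmas.

\begin{lemma}\label{l-orb}
Away from $x$, the germ $X$ has only quotient singularities.
\end{lemma}

\begin{proof}
Suppose that the locus of non-quotient points has a component $\Sigma\ni x$ of dimension $k>0$, with prime ideal $\fp$. Vector fields are tangent to $\Sigma$. We claim that they span $T_\Sigma$ generically.

Let $\alpha\in\Omega_R$ with $\alpha|_\Sigma\ne0$, and let $v$ be a divisorial valuation with centre $\Sigma$. Modulo $p$, we have $\xi^e\alpha\notin\fm_v\Omega_v$ for all $e$. So for each $e$ there is a vector field $\theta$ with $v((\xi^e\alpha)(\theta))\le L$, where $L$ does not depend on $e$. For large $e$, strong $F$-regularity of $R_\fp$ gives a $\varphi$ sending this element to a unit. Then $\alpha(\theta_\varphi)\notin\fp$, which proves the claim.

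Let $y\in\Sigma$ be a closed point which is generic over a field of definition. Then $(X,y)$ is liftable, and $(X,y)\cong X_1\times\A^k$ by the claim. The universal quasi-\'etale cover $X_1'$ of $X_1$ is singular, klt and liftable. By induction it is not factorial. So it carries a Weil divisor $D$ which is not $\Q$-Cartier.

Pull $D$ back to $X_1'\times\A^k$, and replace it by a multiple such that the section rings of $\pm D$ are generated in degree one. The ideal $\fa=\Gamma(D)\Gamma(-D)$ has zero locus $\{0\}\times\A^k$. By Lemma \ref{l-perm}(3), it satisfies the hypothesis of Lemma \ref{l-rees}. One of its Rees valuations restricts to a liftable valuation of $X$ with centre $\Sigma$. This contradicts Proposition \ref{p-val}.
\end{proof}

\begin{lemma}\label{l-divergence}
Some vector field on $X$ has non-zero divergence at $x$.
\end{lemma}

\begin{proof}
Represent $X$ by a small affine variety, and put $U=X\setminus\{x\}$. Let $Y\to X$ be a log resolution which is an isomorphism over $X_\reg$, with reduced exceptional divisor $E$. Take an exceptional divisor $H\ge E$ with $-H$ sufficiently ample. The inclusion
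\[
\Omega_Y^\bullet(\log E)(-H)\subseteq\Omega_Y^\bullet(\log E)(-E)
\]
is a quasi-isomorphism. By Serre vanishing, $\HH^n$ of the first complex is a quotient of $H^0(\omega_Y(E-H))\subseteq\fm\,\omega_X$. Since $X$ is canonical, $\vol$ defines a class in $\HH^n$ of the second complex. After changing $\vol$ by an element of $\fm\,\omega_X$, we may assume that this class is zero.

The second complex maps to the Du Bois complex $\underline\Omega_X^\bullet$, compatibly with the Hodge filtration $F$. Since $\underline\Omega^0_X=\OO_X$ \cite{Kov99} and $H^{n-1}(X,\OO_X)=0$, the class of $\vol$ vanishes already in $\HH^n(X,F^1\underline\Omega_X^\bullet)$. By Lemma \ref{l-orb} and \cite{DB81}, we have $\underline\Omega_U^\bullet=\Omega_U^{[\bullet]}$. Hence
\begin{equation}\label{e-zero}
[\vol]=0\quad\text{in }\HH^n(U,\Omega_U^{[\ge1]}).
\end{equation}

Reduce \eqref{e-zero} modulo $p$. The formula $\rho(\alpha)\wedge\beta=C(\alpha\wedge\xi\beta)$ defines a retraction $\rho:\Fr_*\Omega^{[i]}\to\Omega^{[i]}$ of $\xi$ which kills exact forms. So $K^\bullet=\ker\rho$ is a direct summand of the complex $\Fr_*\Omega_U^{[\bullet]}$. It contains $\vol$, which is generically exact.

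The sheaves $\Omega^{[i]}$ are Cohen--Macaulay on $U$. So $H^j(U,\Omega^{[i]})$ is finite-dimensional for $1\le j\le n-2$, of the same dimension as $H^j(U,\Fr_*\Omega^{[i]})$. Thus $H^j(U,K^i)=0$ in this range, and the edge map
\[
H^0(K^n)/dH^0(K^{n-1})\longrightarrow\HH^n(U,K^{\ge1})
\]
is injective. By \eqref{e-zero}, $\vol=d(\iota_\theta\vol)$ for some vector field $\theta$ modulo $p$. All vector fields vanish at $x$, so the divergence at $x$ is an $R$-linear functional. It is therefore non-zero on some generator of $\Der(R)$ over $\C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-cone}]
Take $\theta$ as in Lemma \ref{l-divergence}, and let $\mathfrak j\cdot\vol$ be the image of $\Omega_R^n$ in $\omega_X$. If $\theta$ were nilpotent on $\fm/\fm^2$, it would be nilpotent on $\mathfrak j/\fm\mathfrak j$ and on $(\mathfrak j/\fm\mathfrak j)\cdot\vol$. Its divergence would then vanish at $x$. So the semisimple part of $\theta$ is non-zero, and $\Gm$ acts non-trivially on $\widehat R$.

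This action can be algebraized. Indeed, after a formal change of coordinates the ideal of $X$ is generated by semi-invariant series. Each is a finite combination of monomials, whose coefficients are series in the invariant monomials. Apply nested Artin approximation \cite{Pop86} to these coefficients, to the change of coordinates, and to the matrices relating the two sets of generators. We find that $X$ is the germ of an affine $\Gm$-variety $\Spec\bigoplus R_k$ at a fixed point.

We may assume that positive weights occur. For $k>0$ sufficiently divisible, $R_{pk}=R_k^p$ for all $p$. With homogeneous splittings, the ideal $(R_k)$ satisfies the hypothesis of Lemma \ref{l-rees}. Apply Proposition \ref{p-val} to one of its Rees valuations.
\end{proof}

\section{Curves through the vertex}

The goal of this section is the following.

\begin{proposition}\label{p-curves}
Let $X=\Spec R$ be positively graded of dimension $n$, admissible and liftable at its vertex $x$. Then $X$ is a cylinder.
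\end{proposition}

Suppose that it is not. We use homogeneous splittings, and we put $P=\Proj R$. Embed $X\subseteq\A^l$ by coordinates $x_i$ of weights $w_i$, with greatest common divisor one.

The variety $\Proj R[z]$, with $z$ of weight one, is klt Fano, and $\Gm$ acts freely in codimension one on its cone. Take a general free curve from Theorem \ref{t-xu}, lift it to the cone and project to $X$. This gives a map
\[
\gamma:\A^2\setminus\{0\}\to X_\reg
\]
whose coordinates are binary forms of degrees $dw_i$, for some $d\ge1$, and whose deformations cover $X$.

\begin{notation}\label{n-curves}
We write $\gamma(t)=\gamma(1,t)$ and $\gamma(\infty)=\gamma(0,1)$.
\begin{enumerate}
\item $M$ is the normalization of the component through $\gamma$ of the space of all such tuples of forms mapping $\A^2$ to $X$. The map $\ev:M\to X$ is $\gamma\mapsto\gamma(0)$.

\item For general $\gamma$, the sheaf $\gamma^*T_X$ defines a globally generated subbundle $\Lambda\subseteq\bigoplus\OO_{\PP^1}(dw_i)$, and $T_\gamma M=H^0(\Lambda)$.

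\item Linear substitutions in $\A^2$, including degenerate ones, preserve the family. So it contains the curves $t^d\cdot y$ for general $y\in X$. Hence $\ev^{-1}(x)$ has a component $S$ on which $\gamma\mapsto\gamma(t)$ is dominant for general $t$. Let $c\le n$ be its codimension.

\item $\cW\subseteq\Omega_{K(M)}$ is the $\OO_M$-module generated by the differentials of the coefficients of $\gamma$.

\item $\widetilde M$ is the normalized blowup of the ideal $\ev^*(R_k)$, with $k$ sufficiently divisible. It maps to $P$. We fix an exceptional divisor $E$ of $\widetilde M$ with image $S$, and call its valuation $\nu$.
\end{enumerate}
\end{notation}

Let $B\supseteq S$ be a prime divisor of $M$ which does not dominate $X$. By (3), it is not stable under translations of $t$, so its translates cover $M$. A general curve avoids any given subset of codimension two and is transversal to any given divisor. Therefore
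\begin{equation}\label{e-div}
\ev(B)\text{ is dense in a divisor, and }\ev\text{ is unramified along }B .
\end{equation}

Let $\mu$ be a divisorial valuation of $K(M)$ whose centre contains $S$. The saturation $\Lambda_\mu$ of $\Lambda$ in $\bigoplus\OO(dw_i)$ over the regular surface $\PP^1_{\OO_\mu}$ is reflexive, hence locally free. Let $\overline\Lambda_\mu$ be its closed fibre. Derivations of $K(S)$ lift to $\OO_\mu$. So $T_S\subseteq H^0(\overline\Lambda_\mu)$, where $T_S$ is the generic tangent space of $S$ with scalars extended.

These sections generate $\overline\Lambda_\mu$ generically, so $\overline\Lambda_\mu$ is nef. Hence $H^0(\Lambda_\mu)$ commutes with base change and surjects onto $\Lambda_\mu|_{t=0}$. Dually, $\cW\OO_\mu=H^0(\Lambda_\mu)^\vee$ has the direct summand
\[
L_\mu=(\Lambda_\mu|_{t=0})^\vee=\cW\OO_\mu\cap\big(\Omega_{K(X)}\otimes K(M)\big).
\]
If the centre of $\mu$ is $S$, we let $\res$ denote restriction to $T_S$, and $r_\mu$ the rank of $\res L_\mu$. Note that $r_\mu\ge n-c$.

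\begin{lemma}\label{l-M}
Modulo $p$, the splitting $\xi$ extends to a splitting of $K(M)$ which preserves $\cW$. Every exceptional divisor of $\widetilde M$ is invariant and dominates $P$.
\end{lemma}

\begin{proof}
For $\alpha\in\Omega_R$, let $[\alpha]_j\in\cW$ be the coefficient of $t^j$ in its pull-back by $\gamma(t)$, with $t$ held constant. Use the same notation for functions. Put
\[
\xi[\alpha]_j=[\xi\alpha]_{pj}.
\]
This is well defined. Indeed, $\Omega_{K(M)}$ is generated by the $[dx_i]_j$, subject to $[dx_i]_j=0$ for $j>dw_i$ and to $[dG]_j=0$ for $G$ in the ideal of $X$. Homogeneity preserves the first relations, and $p$-linearity the second.

If $\xi(da)=a^{p-1}da+db$, then
\[
\xi(d[a]_j)=[a]_j^{p-1}d[a]_j+d\big([b]_{pj}+Q\big),
\]
where $Q$ is the integral polynomial $([a^p]_{pj}-[a]_j^p)/p$ in the $[a]_i$. So $\xi$ is a splitting, and Lemma \ref{l-rees} applies to $\ev^*(R_k)$ in the ring generated by the coefficients of $\gamma$. Thus the valuation $v$ of any exceptional divisor is invariant.

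Suppose that $v$ is non-trivial on $K(P)$. Its restriction is then divisorial and invariant. Choose $g\in R_k$ of minimal value, and put
\[
w\Big(\sum a_i\Big)=\min_i\big(v(a_i)-i\,v(g)/k\big),\qquad a_i\in R_i .
\]
This is a divisorial valuation over $X$. Its lattice is spanned by that of $v|_{K(P)}$ and by $\dlog g$, so it is invariant. Since $w(g)=0$, its centre is a cone of positive dimension. This contradicts Proposition \ref{p-val}.
\end{proof}

Modulo $p$, let $\OO^{sh}$ be the strict henselization of $M$ at the generic point of $S$. Define the $\F_p$-vector space
\[
\Xi=\Fix(\cW\OO^{sh})\cap\big(\Omega_{K(X)}\otimes K(M)^{\mathrm{sep}}\big).
\]
Its elements are fixed forms of $X$.

\begin{lemma}\label{l-r}
Modulo $p$, restriction maps a basis of $\Xi$ to a basis of $\res L_\mu$. In particular, $r=r_\mu$ is the same for all $\mu$ centred at $S$.
\end{lemma}

\begin{proof}
Since $\nu$ is invariant, $\res$ induces a splitting on $K(S)$. A fixed form with zero restriction lies in $\fm_\nu\Omega_\nu$, so it is zero. By Lemma \ref{l-basic}(4), $\xi$ is topologically nilpotent on $\cW\OO^{sh}$ modulo the span of its fixed forms. So passing to $\cW\OO_\mu^{sh}$ creates no new fixed forms, and $\Fix(L_\mu\OO_\mu^{sh})=\Xi$. The determinant of $\xi$ on the stable subspace $\res L_\mu$ is non-zero. By Lemma \ref{l-basic}(4) again, this subspace is spanned by $\res\Xi$. To compare two valuations, use a reduction which is general for both.
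\end{proof}

\begin{claim}\label{cl-positive}
We have $r>0$.
\end{claim}

\begin{proof}
Suppose $r=0$. Then $c=n$, and $T_S=t\,H^0(\overline\Lambda_\mu(-1))$ for every $\mu$ centred at $S$, by dimension. So $\overline\Lambda_\mu(-1)$ is globally generated by $t^{-1}T_S$, and $\overline\Lambda_\mu$ does not depend on $\mu$.

Consider the rational maps $\gamma\mapsto H^0(\Lambda)$ and $\gamma\mapsto tH^0(\Lambda(-1))$ to Grassmannians. Each has the same limit along all these valuations, so both are regular at the generic point of $S$. The quotient of the two tautological bundles is a vector bundle. By \eqref{e-div}, it agrees with $\ev^*T_X$ over $X_\reg$. As $c=n$, a slice to $S$ at a general point is finite over the germ $X$. Hence $\Omega_X^{[1]}$ pulls back reflexively to a free module $\cE$ on a finite Galois cover of this germ, with group $G$.

The inertia group of a divisor acts trivially on the restriction of $\cE$ to that divisor, hence on the closed fibre of $\cE$. These groups generate $G$, because $X_\reg$ is simply connected. So $\cE$ has an invariant basis, and $\Omega_X^{[1]}=\cE^G$ is free. By \cite[Theorem 6.1]{GKKP11}, the klt germ $X$ is smooth, contrary to our assumption.
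\end{proof}

The map $E\to P\times S$ is finite onto its image, and $E$ dominates both factors. Let $N\subseteq\Omega_{K(E)}$ be the intersection of the subspaces pulled back from $P$ and from $S$. These two subspaces span, so $\dim N=n-c$.

Modulo $p$, the fixed forms of $X$ have weight zero. Those in $\Xi$ are regular along $E$, so they have no $\dlog g$ component and come from $P$. Their restrictions to $E$ therefore lie in $N$. As $r\ge n-c$, we get $r=n-c$, and $\Xi$ spans $N$.

Thus $N$ is defined over a finite extension of $K(P)$ modulo $p$, and hence also over $\C$. Let $K'\subseteq K(E)$ be its field of definition over $K(P)$. Let $P'$ and $X'$ be the normalizations of $P$ in $K'$ and of $X$ in $K(X)K'$. Then $N$ is the conormal space of a foliation on $P'$. Its general leaves are the images of the components of the general fibres of $E\to S$. So it is given by a dominant rational map $P'\dashrightarrow T$ with $\dim T=r$.

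The branch divisors of $X'\to X$ are homogeneous. Let $D'$ be a prime divisor of $P'$ with image $D\subseteq P$. We use the same letters for their cones.

\begin{claim}\label{cl-hor}
If $D'$ dominates $T$, then $X'\to X$ is unramified along $D'$.
\end{claim}

\begin{proof}
A general point of $D'$ lies on a general leaf. So the normalization of $E$ has a point $b$ over the generic points of both $D'$ and $S$. Modulo $p$, let $V$ be the strict henselization of $\widetilde M$ at the image of $b$. The forms of $\Xi$ are defined on $V$. So $V\to P$ lifts to $P'$, and we choose the lift that agrees with the given one on the branch of $E$ at $b$. It sends the closed point to the generic point of $D'$.

An equation of $D$ vanishes on some prime divisor $B$ of $V$, which then dominates $D'$. By Lemma \ref{l-M}, $B$ is not exceptional, so it is a branch of a divisor of $M$ containing $S$. By \eqref{e-div}, it is unramified over $X$. Hence so is $D'$.
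\end{proof}

\begin{claim}\label{cl-ver}
If $D'$ does not dominate $T$, then $X'\to X$ is unramified along $D'$.
\end{claim}

\begin{proof}
Choose $g\in K(T)$ with $\ord_{D'}g\ne0$. Modulo $p$, the form $\dlog g$ lies in the span of $\Xi$. Work over the strict henselization of $X$ at $D=\{y=0\}$, with a valuation of the separable closure extending $\ord_{D'}$. It suffices to show that the inertia group preserves $\Xi$.

Take $\omega_1,\dots,\omega_{n-1}$ as in Lemma \ref{l-basic}(5). We may assume that $\omega_1,\dots,\omega_j$ span the intersection of $\Xi$ with $\sum\F_p\omega_i$. Up to a unit,
\[
\dlog g=\dlog y+\sum\beta_i\omega_i ,
\]
where the $\beta_i$ are integral elements of a tame extension. The space of all fixed forms has dimension $n$. So $\Xi$ is spanned by $\omega_1,\dots,\omega_j$ and one more fixed form $\omega$, and
\[
\omega\equiv\epsilon\Big(\dlog y+\sum_{i>j}\beta_i\omega_i\Big)\mod(\omega_1,\dots,\omega_j).
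\]
The equation $\xi\omega=\omega$ gives $\epsilon^{p-1}=y^{p-1}/a$, with $a$ as in Lemma \ref{l-basic}(5). So $\epsilon$ is integral.

Let $\iota$ be an element of the inertia group. Then $\iota\epsilon=\lambda\epsilon$ with $\lambda\in\F_p^*$, and $\iota\omega=\lambda\omega+\sum c_i\omega_i$ with $c_i\in\F_p$. For $i>j$ we have $c_i=\lambda\epsilon(\iota\beta_i-\beta_i)$, which lies in the maximal ideal. So $c_i=0$, and $\iota\omega\in\Xi$.
\end{proof}

\begin{proof}[\textbf{End of Proof of Proposition \ref{p-curves}}]
By Claims \ref{cl-hor} and \ref{cl-ver}, $X'\to X$ is quasi-\'etale, hence an isomorphism. So $N$ defines a saturated graded subsheaf $\mathcal N\subseteq\Omega_X^{[1]}$ of rank $r>0$. As $X$ is factorial, $\det\mathcal N$ is generated by a homogeneous form $\alpha$. Its weight is not zero, since the variety $P$ is of Fano type and has no reflexive $r$-forms \cite[Theorem 5.1]{GKKP11}.

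Modulo $p$, we have $\xi\alpha=a\alpha$, where $a\in R$ is non-zero and homogeneous of non-zero weight. So $a(x)=0$, and $\ev^*a$ vanishes on a divisor $B$ of $\Spec\OO^{sh}$. By \eqref{e-div}, at the generic point of $B$ the sheaf $\ev^*\mathcal N$ is a direct summand of $\cW$, with determinant generated by $\alpha$. It contains $\Xi$, so it has a basis of fixed forms by Lemma \ref{l-basic}(4). Then $a$ is a unit along $B$, a contradiction.
\end{proof}

\section{Proofs of the Main Theorem and its corollaries}

\begin{proof}[Proof of Theorem \ref{t-smooth}]
We use induction on the dimension $n$, the case $n\le1$ being clear. By Propositions \ref{p-cone} and \ref{p-curves}, the germ is a cylinder $X_1\times\A^1$. The factor $X_1$ is admissible and liftable, hence smooth.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $X_1$ be the universal quasi-\'etale cover of $X$, with Galois group $G$. Let $Z$ be the Cox cover and $\mathbb T$ its torus. We show that each of (1) and (3) makes $Z$ smooth, and that the smoothness of $Z$ implies (1) and (2). Clearly (2) implies (3).

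Assume (3). Toric germs are liftable, with $\xi$ fixing the forms $\dlog\chi$ of characters. So $Z$ is liftable by Lemma \ref{l-perm}, and smooth by Theorem \ref{t-smooth}.

Assume (1). The pull-back of a quasi-\'etale cover by a finite map is quasi-\'etale. So $f$ lifts to $X_1$, where it is still contracting. Since $f_*f^*=\deg f$, the map $f^*$ is injective with finite cokernel on $\Cl(X_1)$. It gives a graded endomorphism of the Cox ring $\bigoplus\Gamma(D)$. This endomorphism is finite, because the characteristic polynomial of a section of $f^*D$ has its $j$-th coefficient in $\Gamma(jD)$.

Suppose that it is not contracting at $\fn$. Then some non-zero weight $D$ of $\fn/\fn^2$ is periodic, say $f^*D\sim D$ after iteration. Replace $D$ by a multiple such that the section rings of $\pm D$ are generated in degree one, and put $\fa=\Gamma(D)\Gamma(-D)\subseteq\fm$. The characteristic polynomials show that $\fa$ is integral over $(f^e)^*\fa$ for every $e$. As $\fa\ne0$ and $f$ is contracting, this is impossible. So Theorems \ref{t-lift} and \ref{t-smooth} show that $Z$ is smooth.

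Now suppose that $Z$ is smooth. An extension $H$ of $G$ by $\mathbb T$ acts on $Z$ with quotient $X$. Linearizing, we identify $Z$ with the germ of a representation $V$ of $H$. Then $X_1=V/\!/\mathbb T$ is toric, which proves (2).

For (1), write $H=\mathbb T\cdot H_0$ with $H_0$ finite, and take a large integer $N\equiv1$ modulo $|H_0|$. On a weight space $V_\chi$, consider the homogeneous self-maps of degree $N$ that commute with the stabilizer of $\chi$ in $H_0$. Their values at a vector $v\ne0$ fill the eigenspace that contains $v$, for the stabilizer of the line $\C v$. By a dimension count on these finitely many eigenspaces, a general such map vanishes only at the origin.

Transporting these maps by $H_0$, we get a finite $H_0$-equivariant map $\Phi:V\to V$ with $\Phi(tv)=t^N\Phi(v)$ for $t\in\mathbb T$. It descends to a contracting finite endomorphism of $X=V/\!/H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-isolated}]
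We may assume $\dim X\ge2$. The endomorphism lifts to the universal quasi-\'etale cover $X_1$, whose canonical divisor is Cartier. The lift has degree greater than one, so it is ramified in codimension one. Hence $X_1$ is klt \cite[Theorem B]{BdFF12}, and liftable by Theorem \ref{t-lift}. Its Cox cover is smooth by Lemma \ref{l-perm} and Theorem \ref{t-smooth}, so $X_1$ is toric. Under the additional hypotheses, $X$ is its own Cox cover.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-global}]
Let $X$ be of Fano type. Its universal quasi-\'etale cover $X_1$ exists by \cite{Bra21} and is again of Fano type. The endomorphism lifts to an int-amplified endomorphism $f$ of $X_1$. The Cox ring of $X_1$ is positively graded and, as in Section 2, admissible at its vertex. As above, $f$ induces a finite graded endomorphism of it.

The eigenvalues of $f^*$ on classes of Weil divisors have modulus greater than one \cite{Men20}. So no weight of a generator is periodic, and the induced endomorphism is contracting. By Theorems \ref{t-lift} and \ref{t-smooth}, the Cox ring is a polynomial ring. Thus $X_1$ is toric.

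A rationally connected projective manifold with an int-amplified endomorphism is of Fano type \cite[Corollary 1.4]{Yos21}. It is simply connected, so it equals $X_1$. This answers Question \ref{q-toric}. In Picard number one, every endomorphism of degree greater than one is int-amplified, and the only smooth projective toric variety is projective space. This proves Conjecture \ref{c-pn}.
\end{proof}

\end{document}
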